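\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dirac}{\boldsymbol{\delta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\im}{\operatorname{Im}}

\title{Inverse problem for the Helmholtz equation with finitely many sources:
H\"older stability and polynomial Lipschitz constants for generic wavespeeds}
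\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the recovery of a three dimensional wavespeed from the waves of finitely many point sources. The sources and the receivers lie in an arbitrarily small ball outside the medium. We prove that one finite set of sources, chosen from the a priori bounds alone, determines every wavespeed in an open dense subset of the H\"older class $C^s$, for noninteger $s>100$. The recovery takes finite time and is H\"older stable against all wavespeeds obeying the same bounds. Nothing is assumed about the rays, so caustics and trapping are allowed. The sources can be combined into a single experiment. For Helmholtz data in a frequency band, and perturbations of such a wavespeed by splines on $N$ cells, we obtain Lipschitz stability with a constant and a bandwidth that are polynomial in $N$.
\end{abstract}

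\section{Introduction}

This paper concerns the determination of the wavespeed $c$ in the Helmholtz equation, or in the corresponding wave equation, from a finite number of point sources. We place the sources and the receivers in one small region on one side of the medium. These are the constraints met in reflection seismology and in pulse-echo ultrasound. We write $\rho=c^{-2}$ throughout.

At one frequency the full Dirichlet-to-Neumann map determines $\rho$ \cite{SU87}. The stability is logarithmic \cite{Al}, and no better \cite{Man}. For wavespeeds that are constant on each of $N$ known cells the stability is Lipschitz, with a constant that is at least $\exp(cN^{1/5})$ \cite{BdHQ}. Beretta, de Hoop, Faucher and Scherzer \cite{BdHFS} proved the upper bound $\omega^{-2}\exp(C(1+\omega^2)N^{4/7})$. They note that the exponential growth in the frequency $\omega$, also present in \cite{NUW}, is far from optimal. They also study numerically the seismic case, in which the sources and receivers lie on the top surface. This leaves the question of whether such data, taken over a range of frequencies, can remove the exponential instability.

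With all frequencies and all sources, uniqueness follows from the boundary control method \cite{BK}, which gives stability of $\log\log$ type in general geometry \cite{BKL}. H\"older estimates are known under conditions on the rays, such as simplicity \cite{SU05} or a convex foliation \cite{SUV}. Recent work covers nontrapping media in two and three dimensions \cite{QXZZ,FF3}. For data on a small set, the recovery of a potential can be exponentially unstable \cite{BLOS}; see also \cite{KRS}. Whether instability is typical is studied for the Calder\'on problem in \cite{FS}.

With finitely many sources the problem is formally determined, and less is known. The Bukhgeim--Klibanov method \cite{BuK,SU13} requires a convexity condition and an initial state that fills the medium. A potential is determined by two opposite plane waves \cite{RS}, and there are earlier generic results for potentials \cite{St}. For the wavespeed, there are results near a constant \cite{MPS} and results that distinguish the constant medium from others \cite{ORS}. The single measurement of \cite{HLO} uses infinitely many point sources, dense in the boundary.

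Here we prove the estimate
\begin{equation}\label{intro}
 \|\rho'-\rho\|_{L^\infty}\le C\,E^{\theta}\,\|\rho'-\rho\|_{C^s}^{1-\theta},
\end{equation}
where $E$ measures the difference of finitely many shot records of finite length (Theorem~\ref{main}). It holds for every $\rho$ that satisfies an explicit roughness condition. This condition holds on an open dense subset of $C^s$, and almost surely after an arbitrarily small random perturbation of any medium. The competitor $\rho'$ only has to obey the a priori bounds. It need not be rough, be close to $\rho$, or share its fine structure. The sources depend neither on $\rho$ nor on the accuracy sought. To our knowledge, even the uniqueness statement is new for these data. Since \eqref{intro} is homogeneous, it also gives Lipschitz constants that are polynomial in the number of unknowns (Theorem~\ref{band}).

The proof uses the fine structure of $\rho$ as a field of unknown reflectors. One reflector is seen from several sources. If $\rho'$ fits the data, the phase shifts caused by the travel time errors must agree for all of them. This is the principle of migration velocity analysis \cite{SC,SdH} and of speed of sound imaging from ultrasound speckle \cite{Jae}. A geometric counterpart is \cite{KLU}, and roughness is exploited in a different way in \cite{LPS}. We extract the reflections with Beylkin's change of variables \cite{Bey}, and we control the errors with the Hadamard parametrix \cite[\S17.4]{Ho} and the classical commutator method for conormal waves. The new steps are the justification of the principle for the full nonlinear problem, where later arrivals produce false images \cite{NS}, and an algebraic argument showing that finitely many sources suffice.

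The result has limits. The exponent $\theta$ is very small, and we have not tried to lower the threshold $s>100$. Neither $C^\infty$ nor piecewise constant wavespeeds are covered, and \eqref{intro} is false at $\rho=1$ (Remark~\ref{necessary}). Section~\ref{sec2} proves \eqref{intro}, and Section~\ref{sec3} treats band-limited data.

\section{Inverse problem with finitely many shot records as the data}\label{sec2}

\subsection{Direct problem and rough wavespeeds}

\begin{assumption}\label{apriori}
$\Omega\subset\R^3$ is a bounded Lipschitz domain, and $U=B(o,2R)$ is a ball with $\overline U\cap\overline\Omega=\emptyset$. The number $s>100$ is not an integer, and $M>1$.
\end{assumption}

We call $\Omega,U,s,M$ the a priori data. Let $\mathcal X$ be the space of real functions in $C^s(\R^3)$ that vanish outside $\Omega$, and put
\[
 \cW=\{\rho\in1+\mathcal X:\ \rho\ge1/M,\ \|\rho\|_{C^s}\le M\}.
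\]
Fix a compact neighborhood $\Omega'$ of $\overline\Omega$ disjoint from $\overline U$. All media below equal $1$ outside $\Omega'$ and lie between fixed positive constants. The travel time $\phi_\rho(x,y)$ is the distance in the metric $\rho\,\mathrm dx^2$.

We write $|f|_j(x)=\max_{|\alpha|\le j}|\partial^\alpha f(x)|$. Suppose that $\|f\|_{C^m(B(x,C_1h))}\le C_1$, and that $|f|\le C_1h^m$ on some ball of radius $h\le1$ inside $B(x,C_1h)$. Then Taylor's formula and the equivalence of norms on polynomials give
\begin{equation}\label{taylor}
 |f|_j(x)\le C(C_1,m)\,h^{m-j},\qquad j\le m .
\end{equation}

For $y\in U$, let $G_\rho(x,y,t)$ be the solution of
\[
 P_\rho G_\rho=\dirac_y(x)\dirac(t),\qquad P_\rho=\rho\,\partial_t^2-\Delta,\qquad G_\rho=0\ \text{ for }t<0 .
\]
We use the transform $\hat u(z)=\int e^{\ii zt}u(t)\dd t$. Thus $\hat G_\rho(x,y,\omega)$ is the outgoing Green function of $-\Delta-\omega^2c^{-2}$. Denoting convolution in time by $*$, we set
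\[
 \cB[f;u,v](t)=-\partial_t^2\int f(x)\,\big(u(x,\cdot)*v(x,\cdot)\big)(t)\dd x .
\]

\begin{lemma}\label{direct}
Let $b,y\in U$, $0<\im z\le1$ and $|z|\ge1$, and put $\mathcal G_\rho=(-\Delta-z^2\rho)^{-1}$. Then
\[
 \|\mathcal G_\rho\|_{L^2\to L^2}\le\frac{C}{|z|\im z},\qquad
 \|\hat G_\rho(\cdot,y,z)\|_{L^2(\Omega')}\le\frac{C|z|}{\im z}.
\]
For two media $\rho,\rho'$,
\begin{equation}\label{identity}
 D_{\rho'}(b,y,\cdot):=(G_{\rho'}-G_\rho)(b,y,\cdot)=\cB[\rho'-\rho;\,G_{\rho'}(\cdot,y),\,G_\rho(\cdot,b)] .
\end{equation}
On bounded time intervals, $\partial_t^{-2}G_\rho(\cdot,y)$ is bounded in $L^2$ over $\Omega'$. If $f$ is supported in $\Omega'$, then $\cB[f;G_{\rho'}(\cdot,y),G_\rho(\cdot,b)]$ is $O(\|f\|_{L^\infty})$ in $H^{-8}$ on such intervals.
\end{lemma}

\begin{proof}
The operator $-\rho^{-1}\Delta$ is self-adjoint and nonnegative in $L^2(\rho\,\mathrm dx)$, and the distance from $z^2$ to $[0,\infty)$ is at least $|z|\im z$. This gives the first bound. The second follows from $\hat G_\rho=\hat G_1+z^2\mathcal G_\rho((\rho-1)\hat G_1)$. The resolvent identity and the symmetry of $\hat G_\rho$ give \eqref{identity}. The remaining claims follow from Plancherel's theorem on the line $\im z=1$.
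\end{proof}

Fix $m\in C_c^\infty(B(0,1))$ with $m(0)=1$. For $x_1\in\R^3$ and $k=|\xi_1|\ge10$, define
\begin{equation}\label{packet}
 \Phi(x)=\frac1{(2\pi)^3}\int m\Big(\frac{\xi-\xi_1}{k^{2/3}}\Big)e^{\ii\xi\cdot(x-x_1)}\dd\xi,\qquad
 \cT f(x_1,\xi_1)=\int f\,\Phi\dd x .
\end{equation}
The packet $\Phi$ has a fixed $L^1$ norm and frequencies of size $k$. Hence
\begin{equation}\label{upper}
 |\cT f(x_1,\xi_1)|\le Ck^{-s}\|f\|_{C^s}.
\end{equation}
We call a medium rough if this bound is nearly attained near every point and every direction.

\begin{definition}\label{rough}
Let $k_0\ge10$. We write $\rho\in\cR(k_0)$ if, for all $k\ge k_0$, $x\in\Omega$ and $\nu\in S^2$, there is a pair $(x_1,\xi_1)$ with
\[
 |x_1-x|+\Big|\frac{\xi_1}{|\xi_1|}-\nu\Big|\le k^{-1/4},\qquad k\le|\xi_1|\le4k,\qquad
 |\cT\rho(x_1,\xi_1)|\ge|\xi_1|^{-s-1/20}.
\]
\end{definition}

\begin{proposition}\label{generic}
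There is a random function $g\in\mathcal X$, with $\|g\|_{C^s}\le C$, that has the following property. For every $\rho_0\in1+\mathcal X$ and every $t>0$, almost surely $\rho_0+tg$ is an interior point of some $\cR(k_0)$ in $1+\mathcal X$. In particular, $\bigcup_{k_0}\cR(k_0)$ contains an open dense subset of $1+\mathcal X$.
\end{proposition}

\begin{proof}
Let $k$ run through the large powers of $4$. Take maximal $\frac1{10}k^{-1/4}$-separated subsets of $\Omega$ and of $S^2$. To each of the $O(k^{5/4})$ resulting pairs $(x,\nu)$ assign $\lceil k^{1/5}\rceil$ points $x_\alpha$ within $\frac1{10}k^{-1/4}$ of $x$, and put $\xi_\alpha=k\nu$. We can arrange that the balls $B(x_\alpha,k^{-1/2})$ of one scale are disjoint and lie in $\Omega$. Indeed, each $x$ needs $O(k^{7/10})$ balls, and the cone condition leaves room for $ck^{3/4}$.

Take a real $\varphi\in C_c^\infty(B(0,1))$ equal to $1$ near $0$, and independent fair signs $\epsilon_\alpha$. Put
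\[
 g(x)=\sum_k\sum_\alpha\epsilon_\alpha\,k^{-s}\varphi\big(k^{1/2}(x-x_\alpha)\big)\cos\big(\xi_\alpha\cdot(x-x_\alpha)\big).
\]
The derivatives of order $j$ of the inner sum are $O(k^{j-s})$. Since $s$ is not an integer, $\|g\|_{C^s}\le C$. Moreover,
\[
 \cT g(x_\alpha,\xi_\alpha)=\tfrac12\epsilon_\alpha k^{-s}+O(k^{-\infty}).
\]
Here the other terms of scale $k$ are negligible because $\Phi$ decays rapidly beyond distance $k^{-2/3}$. The terms of a scale $k'\ne k$ contribute $O(\max(k,k')^{-\infty})$, by integration by parts.

For a given pair $(x,\nu)$, the probability that $\epsilon_\alpha\operatorname{Re}\cT\rho_0(x_\alpha,\xi_\alpha)<0$ for all its indices $\alpha$ is at most $2^{-k^{1/5}}$. By the Borel--Cantelli lemma, almost surely every pair of every large scale has an index with $|\cT(\rho_0+tg)(x_\alpha,\xi_\alpha)|\ge tk^{-s}/3$. By \eqref{upper}, the lower bound $tk^{-s}/4$ survives all small perturbations in $C^s$. This implies the condition in Definition~\ref{rough} for large $k_0$.
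\end{proof}

\subsection{First arrivals and reflected waves}\label{secwaves}

We shall recover $\rho$ in layers of increasing $r(x)=\phi_\rho(x,o)$. A \emph{configuration} is a triple $(\rho,x_0,y_0)$, where $\rho\in\cW$, $x_0\in\Omega'$, and $y_0$ is the point at arclength $R$ on a minimizing geodesic from $o$ to $x_0$. The configurations form a compact set when $\cW$ carries the $C^{100}$ topology. Fix one, and write
\[
 \phi_y=\phi_\rho(\cdot,y),\qquad r_0=r(x_0),\qquad d_0=\phi_{y_0}(x_0)=r_0-R>R .
\]
The segment from $y_0$ to $x_0$ extends backwards as a minimizing geodesic, so it contains no cut point of $y_0$. Since minimizing paths have no corners, we also have
\begin{equation}\label{touch}
 \{\phi_{y_0}\le d_0\}\subset\{r\le r_0\},\qquad \{\phi_{y_0}\le d_0\}\cap\{r\ge r_0\}=\{x_0\}.
\end{equation}
These two facts take the place of any hypothesis on the rays.

We use constants $\delta_0\gg\delta_1\gg\delta\gg\delta_2\gg\delta_3$. Each is small in terms of the a priori data and the preceding ones. By compactness they can be chosen independently of the configuration.

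Call a medium $\varrho$ \emph{close} if $\|\varrho-\rho\|_{C^{99}}\le\delta_0^2$. Choose $\delta_0$ so that the following holds for close $\varrho$, for $|y-y_0|<\delta_0$, and for $x$ in the tube
\[
 \mathcal O=\{\phi_{y_0}+\phi_{x_0}<d_0+10\delta_0\}.
\]
The point $x$ is not a cut point of $y$, and the minimizing geodesic from $y$ to $x$ is the only geodesic between them near the segment. This is possible by the implicit function theorem. Define amplitudes $A_0,\dots,A_{10}$ along these geodesics by
\[
 2\nabla\phi_\varrho\cdot\nabla A_i+(\Delta\phi_\varrho)A_i=\Delta A_{i-1},\qquad A_{-1}=0,
\]
with $A_0=1/(4\pi|x-y|)$ and $A_i=0$, $i\ge1$, near $y$. Away from $x=y$, the travel time is bounded in $C^{95}$ and the amplitudes are bounded in $C^{60}$, jointly in $(x,y)$. In these norms they are Lipschitz functions of $\varrho\in C^{99}$. Also $A_0(x,y)$ is positive, and it is a smooth function of the second order jet of $\phi_\varrho$ at $(x,y)$ (the van Vleck formula).

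Put $B=B(x_0,\delta_1)$ and $Y=B(y_0,\delta/2)$, and define
\[
 w(x)=\phi_{y_0}(x)-d_0+|x-x_0|^2,\qquad L_a=\{x\in B:\ w(x)<a\}.
\]
For small $\delta_1$, the ball $B$ is geodesically convex for close media. In $B$, the function $w$ increases at rate at least $1/2$ along their unit speed minimizing geodesics from $Y$.

Now let $\rho'\in\cW$ with $\rho'\ne\rho$. Write $\rho'-\rho=\lambda q_0$, where $\lambda=\|\rho'-\rho\|_{C^s}\le2M$. Assume that
\begin{equation}\label{known}
 |q_0|\le\eps\ \text{ on }\{r\le r_0\},\qquad \eps\le\delta^s .
\end{equation}
Moving back along a geodesic towards $y_0$, and using \eqref{touch} and \eqref{taylor}, we find
\begin{equation}\label{flat}
 |q_0|_j\le Ch^{s-j}\ \text{ on }\{\phi_{y_0}\le d_0+4h\},\qquad \eps^{1/s}\le h\le\delta,\quad j\le s.
\end{equation}
Let $\cN_0=\{r\ge r_0,\ \phi_{y_0}\le d_0+3\delta\}$, and let $\cN$ be its $\delta$-neighborhood in travel time. On $\cN$ we have $d_0-\delta\le\phi_{y_0}\le d_0+4\delta$. By \eqref{touch}, for small $\delta$ the $20\delta$-neighborhood of $\cN$ lies in $\frac12B$.

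Take a cutoff $0\le\chi_1\le1$ supported in $\cN$, equal to $1$ on $\cN_0$, with $|\chi_1|_j\le C_j\delta^{-j}$. Put
\[
 q=\chi_1q_0,\qquad \tilde\rho=\rho+\lambda q .
\]
By \eqref{flat}, $\|q\|_{C^{99}}\le C\delta$ and $\|q\|_{L^\infty}\le C\delta^s$, with $C$ independent of $\delta$. Also $\|q\|_{C^s}\le C(\delta)$. Quantities with a tilde refer to $\tilde\rho$, and we abbreviate $G_y=G_\rho(\cdot,y,\cdot)$.

For large $\mu$, let $f^\mu$ be the mollification of $f$ at scale $1/\mu$. We use a compactly supported smooth kernel whose moments of orders $1,\dots,\lfloor s\rfloor$ vanish, so that $\|f-f^\mu\|_{L^\infty}\le C\mu^{-s}\|f\|_{C^s}$. The media $\rho,\tilde\rho,\rho^\mu,\tilde\rho^\mu$ are close. On the bounded region that concerns us, their travel times from points of $Y$ differ from $\phi_{y_0}$ by less than $\delta$. By finite speed of propagation, for $t\le2d_0+3\delta$ an expression $\cB$ formed with their Green functions involves only values in
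\[
 \mathcal D=\{(x,t):\ t\ge0,\ t+\phi_{y_0}(x)\le2d_0+4\delta\}.
\]
We have $|\rho'-\tilde\rho|\le\lambda\eps$ on $\{\phi_{y_0}\le d_0+3\delta\}$. In both media, waves from $Y$ need time at least $d_0+2\delta$ to leave this set. Hence Lemma~\ref{direct} gives
\begin{equation}\label{localize}
 \|(D_{\rho'}-D_{\tilde\rho})(b,y,\cdot)\|_{H^{-8}(0,\,2d_0+3\delta)}\le C\lambda\eps,\qquad b,y\in Y .
\end{equation}

Let $\beta(t)$ be smooth, equal to $1$ for $t\le d_0+\delta_0$ and to $0$ for $t\ge d_0+2\delta_0$. Then $\beta=1$ on the part of $\mathcal D$ above $B$.

\begin{lemma}\label{arrivals}
Let $y\in Y$ and $\omega\ge1$, and put $A(x,y,\omega)=\sum_{i=0}^{10}A_i(x,y)(\ii/\omega)^i$.
\begin{itemize}
\item[(i)] On $B$ we have $\widehat{\beta G_y}=e^{\ii\omega\phi_y}A+\mathsf e$, and likewise for $\tilde\rho$, where
\[
 \|\mathsf e\|_{L^2(B)}\le C\omega^{-8},\qquad \|\tilde{\mathsf e}-\mathsf e\|_{L^2(B)}\le C\lambda\omega^{-8}.
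\]
\item[(ii)] For $j\le8$, the $L^2$ norm of $\partial_t^j(\tilde G_y-G_y)$ on $\mathcal D\cap\{x\notin\frac12B\}$ is at most $C\lambda$.
\item[(iii)] Let $\varrho=\rho^\mu$ or $\tilde\rho^\mu$, and let $\phi=\phi_\varrho(\cdot,y)$. For every multi-index $\alpha$,
\[
 \|\partial^\alpha\phi\|_{L^\infty(B)}\le C_\alpha\mu^{(|\alpha|-3)_+},\qquad
 \big\|\partial_x^\alpha\big(e^{-\ii\omega\phi}\,\widehat{\beta G_\varrho}(\cdot,y,\omega)\big)\big\|_{L^2(B)}\le C_\alpha\mu^{|\alpha|}\omega .
\]
\end{itemize}
\end{lemma}

\begin{proof}
We use energy estimates in the backward cones $\mathcal C=\{t+\phi_\varrho(x,x_0)<d_0+c\,\delta_0\}$, with $c=3$ or $4$. They contain $B\times\{t\le d_0+2\delta_0\}$. The part of $\mathcal C$ where $t\ge\phi_\varrho(x,y)$ lies above $\mathcal O$.

(i) Put $e_0=\dirac$, $e_i(t)=t_+^{i-1}/(i-1)!$, and $H=\sum_{i\le10}A_i\,e_i(t-\phi_y)$. In $\mathcal C$ the remainder $u=G_y-H$ satisfies
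\[
 P_\rho u=F:=(\Delta A_{10})\,e_{10}(t-\phi_y).
\]
Hence $\partial_t^ju$ is bounded in $L^2(\mathcal C)$ for $j\le10$. Next,
\begin{equation}\label{diffrem}
 P_{\tilde\rho}(\tilde u-u)=\tilde F-F-\lambda q\,\partial_t^2u .
\end{equation}
The right side and its first eight time derivatives are $O(\lambda)$ in $L^2$. So the same is true of $\tilde u-u$ in the smaller cone. Finally, the transform of $\beta(t)e_i(t-\phi)$ is $e^{\ii\omega\phi}(\ii/\omega)^i$, up to an error that is $O(\omega^{-\infty})$ together with its derivative in $\phi$. This proves (i).

(ii) If the $\rho$-geodesic from $y$ to $x$ misses $\operatorname{supp}q$, it is also the $\tilde\rho$-geodesic, and $\tilde H=H$ near $x$. Therefore, for $t\le d_0+9\delta$, the difference $\tilde H-H$ is supported within travel time $12\delta$ of $\cN$, and in $\{\phi_{y_0}\ge d_0-3\delta\}$. In particular it is supported in $\frac12B$, and we extend it by zero.

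Let $\beta_1(t)$ be smooth, equal to $1$ for $t\le d_0+8\delta$ and to $0$ for $t\ge d_0+9\delta$. Apply $P_{\tilde\rho}$ to $\tilde G_y-G_y-\beta_1(\tilde H-H)$. For $t<d_0+8\delta$ the result is the right side of \eqref{diffrem}. For later times it is supported in $\{t+\phi_{y_0}\ge2d_0+5\delta\}$, and this set cannot influence $\mathcal D$. The energy estimate gives (ii).

(iii) Consider families of functions with bounds $|\partial^\alpha f|\le C_\alpha\mu^{(|\alpha|-3)_+}$. By the chain rule and Gronwall's inequality, these bounds are preserved by products, compositions, flows over bounded times, and inversion of maps with uniformly invertible differential. They hold for $\varrho$ and $\nabla\varrho$. Thus they hold for $\phi$ on $\mathcal O$, away from $y$.

The fields $Z_i=\partial_i+(\partial_i\phi)\partial_t$ commute with each other and with $\partial_t$. Since $|\nabla\phi|^2=\varrho$,
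\[
 P_\varrho=-\sum_iZ_i^2+2\sum_i(\partial_i\phi)\,\partial_tZ_i+(\Delta\phi)\,\partial_t .
\]
It follows that
\begin{equation}\label{comm}
 [P_\varrho,Z^\alpha]=\sum_{|\alpha'|\le|\alpha|}O(\mu^{|\alpha|-|\alpha'|})\,\partial_tZ^{\alpha'}.
\end{equation}
Take $\chi_0\in C_c^\infty(B(y,R/2))$ equal to $1$ on $B(y,R/4)$, and put $v=G_\varrho-\chi_0G_1$, where $G_1$ is the free Green function. In $\mathcal C$, the distribution $v$ vanishes near $x=y$. It satisfies $P_\varrho v=f_0(x)\dirac(t-\phi)+f_1(x)\dirac'(t-\phi)$, with smooth $f_0,f_1$ independent of $\mu$.

Let $h(t)$ be smooth and vanish for $t<0$. We have $Z_i(t-\phi)=0$. Apply the energy estimate to the functions $\mu^{-|\alpha'|}Z^{\alpha'}(v*h)$, $|\alpha'|\le|\alpha|$, and sum. By \eqref{comm} and Gronwall's inequality,
\[
 \|\partial_tZ^\alpha(v*h)\|_{L^2(\mathcal C)}\le C_\alpha\mu^{|\alpha|}\|h\|_{C^1([0,\,d_0+1])}.
\]
Letting $h$ tend to $t_+$ bounds $\partial_t^{-1}Z^\alpha v$ in $L^2(\mathcal C)$. The claim follows, since $\widehat{Z_if}=e^{\ii\omega\phi}\partial_i(e^{-\ii\omega\phi}\hat f)$.
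\end{proof}

The normalized travel time difference is $\tau(x,y)=\tau_y(x)=(\tilde\phi_y-\phi_y)(x)/\lambda$. The two eikonal equations give
\begin{equation}\label{eikonal}
 2\nabla\phi_y\cdot\nabla\tau_y+\lambda|\nabla\tau_y|^2=q .
\end{equation}
Let $\gamma_t$ be the minimizing geodesic of $\rho+t\lambda q$ from $y$ to $x$. By the first variation formula,
\[
 \tau(x,y)=\frac12\int_0^1\int_{\gamma_t}q\,(\rho+t\lambda q)^{-1/2}\,|\mathrm dx|\dd t .
\]
We differentiate in $(x,y)$ and use the monotonicity of $w$ along $\gamma_t$. With the convention that a supremum over the empty set is zero, this gives
\begin{equation}\label{volterra}
 |\tau|_j(x,y)\le C\int_{-\infty}^{w(x)}\sup_{L_t}|q|_j\dd t,\qquad x\in B,\quad y\in Y,\quad j\le12 .
\end{equation}

Let $\Sigma$ be a disc of radius $\delta/4$, orthogonal to $y_0-o$, with center $y_1\in B(y_0,2\delta_2)$. We shall use receivers $b\in\Sigma$. Since $x_0$ and $y_0$ are not conjugate, the map
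\begin{equation}\label{beylkin}
 (0,\infty)\times\Sigma\ni(\omega,b)\longmapsto\xi=\omega\,\nabla(\phi_y+\phi_b)(x)
\end{equation}
is a diffeomorphism onto a cone whenever $|x-x_0|,|y-y_0|\le3\delta_2$. For small $\delta_2$, all these cones contain a circular cone of fixed aperture around $\nabla\phi_{y_0}(x_0)$. Let $\Gamma$ and $\Gamma'$ be the coaxial cones with one third and two thirds of that aperture. We may assume that $\nabla(\phi_y+\phi_b)(x)\in\Gamma$ when also $|b-y_0|\le3\delta_2$.

With $(\omega,b)$ determined by \eqref{beylkin}, define the \emph{phase shift}
\begin{equation}\label{shift}
 \sigma_y(x,\xi)=\omega\,(\tau_y+\tau_b)(x).
\end{equation}
It is homogeneous of degree one in $\xi$, and bounded in $C^{90}$ for $\frac12\le|\xi|\le3$. Finally, fix $\zeta\in C_c^\infty(2d_0-3\delta,2d_0+3\delta)$ equal to $1$ for $|t-2d_0|\le2\delta$.

\begin{proposition}\label{reflection}
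Let $|x_1-x_0|,|y-y_0|\le2\delta_2$, and let $\xi_1\in\Gamma'$ with $k=|\xi_1|$ large. Suppose that
\begin{equation}\label{smalltau}
 |\tau|_4(x_1,y')\le1/k\quad\text{for all }y'\in Y .
\end{equation}
Then, with $\sigma=\sigma_y(x_1,\xi_1)$,
\[
 \big|e^{\ii\lambda\sigma}\cT\tilde\rho(x_1,\xi_1)-\cT\rho(x_1,\xi_1)\big|
 \le C\lambda k^{-s-3/10}+C\sup_{b\in\Sigma,\ k/C\le\omega\le Ck}\big|\widehat{\zeta D_{\tilde\rho}}(b,y,\omega)\big| .
\]
\end{proposition}

\begin{proof}
We regard $(\omega,b)$ as functions of $\xi$, through \eqref{beylkin} at the point $x_1$. Put $\Psi(x,\xi)=\omega(\phi_y+\phi_b)(x)$. For $f(b,t)$ compactly supported in time, define
\[
 \cM f=\frac1{(2\pi)^3}\int m\Big(\frac{\xi-\xi_1}{k^{2/3}}\Big)
 \frac{e^{-\ii\Psi(x_1,\xi)}\,\hat f(b,\omega)}{\omega^2A_0(x_1,y)A_0(x_1,b)}\dd\xi .
\]
The integration is over a set of volume $O(k^2)$, on which $\omega\sim k$. So $|\cM f|\le C\sup_{b,\,\omega\sim k}|\hat f|$, and it suffices to show that
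\begin{equation}\label{goal}
 \cM(\zeta D_{\tilde\rho})=e^{\ii\lambda\sigma}\cT\tilde\rho-\cT\rho+O(\lambda k^{-s-3/10}).
\end{equation}
Let $\mu=k^{1-1/(30s)}$, $V=\rho-\rho^\mu$ and $\tilde V=\tilde\rho-\tilde\rho^\mu$. Then
\[
 \|V\|_{L^\infty}\le C\mu^{-s},\qquad\|\tilde V-V\|_{L^\infty}\le C\lambda\mu^{-s},\qquad k^{-1/3}\mu^{-s}=k^{-s-3/10}.
\]

\emph{Step 1: decomposition of the data.} On the line $\im z=1$,
\[
 (\hat G_\rho-\hat G_{\rho^\mu})(b,y)=z^2\int V\hat G_y\hat G_b\dd x-z^4\int V\hat G_y\,\mathcal G_{\rho^\mu}(V\hat G_b)\dd x .
\]
By Lemma~\ref{direct} and the resolvent identity, the last term changes by $O(\lambda\mu^{-2s}|z|^6)$ when $\rho$ is replaced by $\tilde\rho$. Take $\chi\in C_c^\infty(B)$ equal to $1$ near the closure of $\frac12B$. Then $\tilde V=V$ on $\operatorname{supp}(1-\chi)$. Subtracting the two expansions, we find that $D_{\tilde\rho}=f_1+f_2+f_3+f_4$ near $\operatorname{supp}\zeta$, where
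\begin{align*}
 f_1&=\cB[\chi\tilde V;\beta\tilde G_y,\beta\tilde G_b]-\cB[\chi V;\beta G_y,\beta G_b],\\
 f_2&=\cB[\lambda q^\mu;\beta G_{\tilde\rho^\mu}(\cdot,y),\beta G_{\rho^\mu}(\cdot,b)],\\
 f_3&=\cB[(1-\chi)V;\tilde G_y-G_y,\tilde G_b]+\cB[(1-\chi)V;G_y,\tilde G_b-G_b],
\end{align*}
and $f_4=O(\lambda\mu^{-2s})$ in $H^{-8}$.

\emph{Step 2: the error terms.} We have $\cM(\zeta f_4)=O(\lambda\mu^{-2s}k^8)$, which is acceptable.

The term $f_3$ contains the reflections of all later arrivals. Move the time derivatives onto the difference of Green functions, and two time integrations onto the other factor. Lemmas~\ref{direct} and~\ref{arrivals}(ii) then give $\|\zeta f_3\|_{C^4}\le C\lambda\mu^{-s}$. Hence $\cM(\zeta f_3)=O(\lambda\mu^{-s}k^{-4})$.

The distributions $f_1$ and $f_2$ have fixed compact support in time, and they are $O(\lambda)$ in $H^{-8}$ by Lemma~\ref{arrivals}. On $\operatorname{supp}(1-\zeta)$ we have $|t-(\phi_y+\phi_b)(x_1)|\ge\delta/2$. Write $\cM$ in the variables $(\omega,b)$ and integrate by parts in $\omega$. Since $\xi$ is linear in $\omega$, each step gains $k^{-2/3}$. Thus $\cM((1-\zeta)f_j)=O(\lambda k^{-\infty})$ for $j=1,2$, and we may drop $\zeta$ from these terms.

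By Lemma~\ref{arrivals}(iii), $\hat f_2$ is an oscillatory integral over a compact subset of $B$. Its phase is $\omega$ times a sum of two travel times, and the gradient of this sum is close to $2\nabla\phi_{y_0}$. Each derivative of the amplitude or of this gradient costs at most $\mu$. So each integration by parts in $x$ gains $\mu/k$, and $\cM f_2=O(\lambda k^{-\infty})$.

\emph{Step 3: the main term.} Lemma~\ref{arrivals}(i) gives
\begin{equation}\label{mainterm}
 \cM f_1=\int\chi\,\big(e^{\ii\lambda\sigma}\tilde V\Phi_2-V\Phi_1\big)\dd x+O(\lambda\mu^{-s}k^{-1}),
\end{equation}
with kernels that we now describe. Write $z=x-x_1$, $v=k^{2/3}z$ and $\xi=\xi_1+k^{2/3}\eta$, and set
\[
 \Phi[\psi,\mathsf a](x)=\frac{k^2e^{\ii\xi_1\cdot z}}{(2\pi)^3}\int m(\eta)\,e^{\ii(\eta\cdot v+\psi)}\,\mathsf a\dd\eta .
\]
Then $\Phi=\Phi[0,1]$, $\Phi_1=\Phi[\psi,\mathsf a]$ and $\Phi_2=\Phi[\psi+\lambda\Theta,\tilde{\mathsf a}]$, where
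\[
 \psi=\Psi(x,\xi)-\Psi(x_1,\xi)-\xi\cdot z,\qquad \Theta=\omega(\tau_y+\tau_b)(x)-\sigma,\qquad
 \mathsf a=\frac{A(x,y,\omega)A(x,b,\omega)}{A_0(x_1,y)A_0(x_1,b)} .
\]
The amplitude $\tilde{\mathsf a}$ has $\tilde A$ in the numerator and the same denominator.

Expand in $z$ by Taylor's formula, recalling that $\nabla_x\Psi(x_1,\xi)=\xi$. For $|\alpha|\le7$ we obtain
\begin{align*}
 |\partial_\eta^\alpha\psi|&\le C_1k^{1-|\alpha|/3}|z|^2, &
 |\partial_\eta^\alpha\Theta|&\le C\big(k^{-1/3}+k^{-|\alpha|/3}|z|\big)+C_1k^{1-|\alpha|/3}|z|^2,\\
 |\partial_\eta^\alpha(\mathsf a-1)|&\le C(|z|+k^{-1/3}), &
 |\partial_\eta^\alpha(\tilde{\mathsf a}-\mathsf a)|&\le C\lambda(|z|+k^{-1/3}),
\end{align*}
where $C_1$ is independent of $\delta_1$. For $\Theta$ we used \eqref{smalltau} when $|\alpha|\le3$, and $k^{1-|\alpha|/3}\le k^{-1/3}$ otherwise. For $\tilde{\mathsf a}$ we used that $\tilde A_0-A_0=O(\lambda/k)$ at $x_1$, again by \eqref{smalltau}.

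Join $(0,1)$ to $(\psi,\mathsf a)$, and $(\psi,\mathsf a)$ to $(\psi+\lambda\Theta,\tilde{\mathsf a})$, by line segments. Note that $k^{2/3}|z|^2=|z||v|\le2\delta_1|v|$. So for small $\delta_1$ and $|v|\ge1$, the total phase has $\eta$-gradient of size at least $|v|/2$ along both segments. Its higher $\eta$-derivatives are $O(|v|)$. Differentiation along the two segments produces amplitudes that are $O(k^{-1/3}\langle v\rangle^2)$ and $O(\lambda k^{-1/3}\langle v\rangle^2)$, respectively. Six integrations by parts in $\eta$ gain $\langle v\rangle^{-6}$. Since $\int k^2\langle v\rangle^{-4}\dd x\le C$, we get
\[
 \|\Phi_1-\Phi\|_{L^1(B)}\le Ck^{-1/3},\qquad\|\Phi_2-\Phi_1\|_{L^1(B)}\le C\lambda k^{-1/3}.
\]

By \eqref{smalltau}, $\sigma=O(1)$, so $\|e^{\ii\lambda\sigma}\tilde V-V\|_{L^\infty}\le C\lambda\mu^{-s}$. In \eqref{mainterm} we may therefore replace $\Phi_2$ by $\Phi_1$, and then $\chi\Phi_1$ by $\Phi$, at a cost $O(\lambda\mu^{-s}k^{-1/3})$. Finally,
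\[
 \int(e^{\ii\lambda\sigma}\tilde\rho-\rho)^\mu\,\Phi\dd x=O(\lambda k^{-\infty}),
\]
because the frequencies of $\Phi$ have size $k$ and $\mu/k$ is a negative power of $k$. This proves \eqref{goal}.
\end{proof}

\subsection{Comparison of finitely many phase shifts}

The numbers $\cT\rho$ and $\cT\tilde\rho$ in Proposition~\ref{reflection} do not depend on the source. So if the data agree and $\cT\rho$ is not too small, the phase shifts of different sources agree. We now show that finitely many such agreements control $q$. A set $S\subset U$ is called $\delta_*$-dense if every point of $U$ lies within distance $\delta_*$ of $S$.

\begin{lemma}\label{sources}
There are $\delta_3,\delta_*>0$, depending only on the a priori data, with the following property. For every configuration and every $\delta_*$-dense set $S$, there are points $y_1,\dots,y_J\in S\cap B(y_0,2\delta_2)$ and finitely many functions $c_{ij}$ on $B'=B(x_0,\delta_3)$ such that
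\[
 \sum_jc_{ij}\nabla\phi_{y_j}=0 ,
\]
and the iterated commutators of lengths $2$ to $9$ of the matrices $Q_i(x)=\sum_jc_{ij}\nabla^2\phi_{y_j}$ span $\mathfrak{sl}_3(\R)$ at each $x\in B'$. The number of these points and functions is uniformly bounded. So are the $C^{12}$ norms of the $c_{ij}$, and of the coefficients that express a fixed basis of $\mathfrak{sl}_3(\R)$ through the commutators.
\end{lemma}

\begin{proof}
We first work at $x_0$. Let $\mathcal Q$ be the space of finite sums $\sum c_y\nabla^2\phi_y(x_0)$, with $y\in B(y_0,\delta_2)$ and $\sum c_y\nabla\phi_y(x_0)=0$.

Take distinct points $y,y'$ of this ball on the same minimizing geodesic from $x_0$. Then $\nabla\phi_y(x_0)=\nabla\phi_{y'}(x_0)=:p$, so $Q=\nabla^2(\phi_y-\phi_{y'})(x_0)$ belongs to $\mathcal Q$. It is also the difference of the two Riemannian Hessians. The eikonal equation gives $Qp=0$. Suppose that $Qv=0$ with $v\perp p$. Then a single Jacobi field with value $v$ at $x_0$ vanishes at both $y$ and $y'$. The metric is flat between these points, so $v=0$. Thus $p$ spans a simple eigenspace of $Q$. The directions $p$ obtained in this way fill an open subset of $S^2$.

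Let $\mathfrak h$ be the Lie algebra generated by $\mathcal Q$ and $I$. We claim that $\mathfrak h=\mathfrak{gl}_3(\R)$. It is closed under transposition, so $\mathfrak h=\R I\oplus\mathfrak k\oplus\mathfrak p$, where $\mathfrak k\subset\mathfrak{so}_3$ and $\mathfrak p$ consists of traceless symmetric matrices. The simple eigendirections of elements of $\mathfrak p$ fill an open set. This has two consequences. First, $\dim\mathfrak p\ge3$, since otherwise these directions would lie on countably many smooth curves. Second, $\mathfrak p$ has no common eigenvector, since they would all be parallel or orthogonal to it. In particular $\mathfrak p$ is not commutative, so $\mathfrak k\ne0$.

The nonzero proper subalgebras of $\mathfrak{so}_3$ are one dimensional. Suppose that $\mathfrak k$ generates the rotations about the third axis. Under these rotations the traceless symmetric matrices split into three inequivalent irreducible parts:
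\[
 \mathfrak p_0=\R\operatorname{diag}(1,1,-2),\quad
 \mathfrak p_1=\langle E_{13}+E_{31},\,E_{23}+E_{32}\rangle,\quad
 \mathfrak p_2=\langle E_{11}-E_{22},\,E_{12}+E_{21}\rangle .
\]
The space $\mathfrak p$ is a sum of some of them. It contains $\mathfrak p_1$, since it has no common eigenvector. By dimension it also contains $\mathfrak p_0$ or $\mathfrak p_2$. In both cases $E_{13}-E_{31}\in[\mathfrak p,\mathfrak p]\subset\mathfrak k$, a contradiction. Hence $\mathfrak k=\mathfrak{so}_3$. This algebra acts irreducibly on the traceless symmetric matrices, and the claim follows.

The spaces $\mathcal V_1=\mathcal Q+\R I$ and $\mathcal V_{n+1}=\mathcal V_n+[\mathcal Q,\mathcal V_n]$ increase strictly until they reach $\mathfrak h$. Since $\dim\mathcal V_1\ge2$, we have $\mathcal V_8=\mathfrak h$. So $\mathfrak{sl}_3(\R)=[\mathfrak h,\mathfrak h]=[\mathcal Q,\mathcal V_8]$ is spanned by commutators of lengths $2$ to $9$.

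Choose finitely many points $y_j$ that produce a basis of $\mathcal Q$ and whose gradients $\nabla\phi_{y_j}(x_0)$ span $\R^3$. When $x$, the $y_j$ and the configuration are perturbed, we can restore each linear relation by adjusting three coefficients. Spanning $\mathfrak{sl}_3(\R)$ is an open condition on traceless matrices. A finite cover of the compact set of configurations now gives $\delta_3$, $\delta_*$ and the uniform bounds.
\end{proof}

From now on $\Sigma$ is centered at the point $y_1$ of Lemma~\ref{sources}. We write $\phi_j,\tau_j,\sigma_j$ for $\phi_{y_j},\tau_{y_j},\sigma_{y_j}$.

\begin{lemma}\label{pointwise}
Let $x\in B'$ and $\kappa>0$. Suppose that $|\tau|_{12}(x,y)^2\le\kappa$ for all $y\in Y$, and that
\[
 |\sigma_j-\sigma_1|_{12}(x,\xi)\le\kappa\qquad\text{for all }j\text{ and all }\xi\in\Gamma\text{ with }1\le|\xi|\le2 .
\]
Then $|q|_2(x)\le C\kappa+C\sup_{y\in Y}|\tau|_2(x,y)$.
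\end{lemma}

\begin{proof}
We write $f\approx_ng$ if the derivatives of $f-g$ up to order $n$ are $O(\kappa)$ at the point $x$. For functions of $(x,\xi)$ this is required for $\xi\in\Gamma$ with $|\xi|\sim1$.

By \eqref{shift}, $\sigma_j(x,\nabla\phi_j+\nabla\phi_b)=\tau_j+\tau_b$ for $b\in\Sigma$. Put $p=\nabla\phi_b$ and $\xi=\nabla\phi_j+p$. Apply $p\cdot\nabla_x$ with $b$ fixed. We have $\nabla^2\phi_b\,p=\frac12\nabla\rho=\nabla^2\phi_j\nabla\phi_j$. Using \eqref{eikonal} for both $b$ and $y_j$, we obtain
\[
 p\cdot\partial_x\sigma_j+(\nabla^2\phi_j\,\xi)\cdot\partial_\xi\sigma_j
 =\xi\cdot\nabla\tau_j+\tfrac\lambda2\big(|\nabla\tau_j|^2-|\nabla\tau_b|^2\big).
\]
Since $|p|=|\nabla\phi_j|$, we have $p=\mathsf R_\xi\nabla\phi_j$, where $\mathsf R_\xi v=2(\xi\cdot v)\xi/|\xi|^2-v$. Put $\sigma=\sigma_1$. By homogeneity and the hypotheses,
\[
 (\mathsf R_\xi\nabla\phi_j)\cdot\partial_x\sigma+(\nabla^2\phi_j\,\xi)\cdot\partial_\xi\sigma\approx_{11}\xi\cdot\nabla\tau_j .
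\]
Multiply by $c_{ij}$ and sum over $j$. The first term cancels. With the notation $\mathsf D_Q=(Q\xi)\cdot\partial_\xi$, we conclude that $\mathsf D_{Q_i}\sigma$ is $\approx_{11}$ to a function that is linear in $\xi$.

The operators $\mathsf D_Q$ preserve linear functions, and $[\mathsf D_Q,\mathsf D_{Q'}]=-\mathsf D_{[Q,Q']}$. Each commutation with a $Q_i$ costs one derivative. By Lemma~\ref{sources},
\[
 \xi_i\,\partial_{\xi_j}\sigma\approx_3l_{ij}(x,\xi),\qquad i\ne j,
\]
with $l_{ij}$ linear in $\xi$. Here we choose orthonormal coordinates in which the axis of $\Gamma$ is $(1,1,1)$, so that no $\xi_i$ vanishes on $\Gamma$. If $i'$ is the third index, the quadratic polynomial $\xi_{i'}l_{ij}-\xi_il_{i'j}$ is $\approx_30$, and so are its coefficients. Hence $l_{ij}\approx_3X_j(x)\xi_i$ for some function $X_j$, and $\partial_{\xi_j}\sigma\approx_3X_j$. By Euler's identity, $\sigma\approx_3X\cdot\xi$.

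It follows that $\tau_1+\tau_b\approx_3X\cdot\nabla(\phi_1+\phi_b)$ for $b\in\Sigma$ with $|b-y_1|\le\delta_2$. Taking $b=y_1$ and subtracting, we get
\begin{equation}\label{tauX}
 \tau_b\approx_3X\cdot\nabla\phi_b .
\end{equation}
Let $\mathsf S$ be the symmetric part of $\nabla X$. Inserting \eqref{tauX} in \eqref{eikonal} gives $q\approx_22\,p\cdot\mathsf Sp+X\cdot\nabla\rho$, where $|p|^2=\rho$. The directions of $p=\nabla\phi_b$ fill a cap of fixed size. So we can choose six receivers for which the matrices $p\otimes p$ form a basis of the symmetric matrices, with uniform bounds. Therefore
\[
 2\mathsf S\approx_2\rho^{-1}(q-X\cdot\nabla\rho)\,I .
\]
Thus the traceless part of $\mathsf S$ is $\approx_20$, and $q\approx_2X\cdot\nabla\rho+\frac23\rho\operatorname{div}X$.

By Liouville's theorem, conformal Killing fields in $\R^3$ have degree at most two. So the linear map that sends the third derivatives of $X$ to the second derivatives of the traceless part of $\mathsf S$ is injective. Hence the third derivatives of $X$ are $O(\kappa)$ at $x$, and $|q|_2(x)\le C\kappa+C|X|_2(x)$. Finally we bound $|X|_2(x)$ by \eqref{tauX}, using three receivers with independent gradients.
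\end{proof}

\subsection{Conditional H\"older stability estimate}

Fix a finite $\delta_*$-dense set $S\subset U$, and numbers $k_0\ge10$, $\ell\ge8$, $T>0$ and $C_0\ge0$. Constants may now depend on these numbers. We allow the data to contain a smooth error that is not small. More precisely, we assume that for all $y\in S$ and $b\in U$,
\begin{equation}\label{data}
 D_{\rho'}(b,y,\cdot)=D'+D'',\qquad\|D'\|_{H^{-\ell}(0,T)}\le\lambda\eps,\qquad\|D''\|_{H^{s+1}(0,T)}\le C_0\lambda .
\end{equation}

\begin{proposition}\label{layer}
There are $a_0,C>0$ with the following property. Let $(\rho,x_0,y_0)$ be a configuration with $\rho\in\cR(k_0)$ and $2r_0\le T$. Let $\rho'=\rho+\lambda q_0\in\cW$, with $\lambda>0$ and $\|q_0\|_{C^s}=1$. Suppose that \eqref{data} holds and that $|q_0|\le\eps$ on $\{r\le r_0\}$. Then
\[
 |q_0|\le C\eps^{1/(s+\ell+1)}\quad\text{on }B(x_0,a_0).
\]
\end{proposition}

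\begin{proof}
Let $0<a\le\delta_3^2/4$ be a constant, to be fixed at the end. The constants $C$ in the argument do not depend on $a$. If $\eps>a^s$, the conclusion is trivial. So we assume $\eps\le a^s$, and we may use the notation of Section~\ref{secwaves}.

Put $\gamma=\sup_{L_a}|q|$. By \eqref{flat}, $\gamma\le Ca^s$, so $\gamma$ is as small as we wish when $a$ is small. On $L_a$ we have $|q_0|\le\max(\gamma,\eps)$, and $L_a$ contains a ball around $x_0$ of radius comparable to $a$. It is therefore enough to derive a contradiction from
\begin{equation}\label{absurd}
 \eps<\gamma^{s+\ell+1}.
\end{equation}

Put $h=\gamma^{1/s}$ and $k=\gamma^{-0.95}$. Since $\nabla w\ne0$, \eqref{taylor} gives $|q|_j\le C\gamma^{1-j/s}$ on $L_{a+h}$. By \eqref{volterra} and $s>100$, on $L_{a+h}\times Y$ we have
\begin{equation}\label{taubound}
 |\tau|_4\le C\gamma^{0.96}=C\gamma^{0.01}k^{-1},\qquad|\tau|_{12}\le C\gamma^{0.88}.
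\end{equation}
The support of $\zeta$ lies in $(R,T-R)$. By \eqref{data}, \eqref{localize} and \eqref{absurd}, for $\omega\sim k$,
\[
 \big|\widehat{\zeta D_{\tilde\rho}}(b,y_j,\omega)\big|\le C\lambda(\eps k^\ell+k^{-s-1})\le C\lambda k^{-s-1}.
\]

Let $x\in\Omega\cap B'\cap L_{a+h/2}$, and let $\nu$ be a unit vector in a fixed small conic neighborhood of $\Gamma$. Take $(x_1,\xi_1)$ from Definition~\ref{rough}. Since $k^{-1/4}\ll h$, we have $x_1\in L_{a+h}$. So Proposition~\ref{reflection} applies to each source $y_j$. Eliminating $\cT\tilde\rho$ between two sources gives
\[
 \big|e^{-\ii\lambda\sigma_j(x_1,\xi_1)}-e^{-\ii\lambda\sigma_1(x_1,\xi_1)}\big|\,|\cT\rho(x_1,\xi_1)|\le C\lambda k^{-s-3/10}.
\]
Both phases are small by \eqref{taubound}. The lower bound on $|\cT\rho|$ therefore yields $|\sigma_j-\sigma_1|(x_1,\xi_1)\le Ck^{-1/4}$. At unit covectors the first derivatives of the $\sigma_j$ are $O(1/k)$, again by \eqref{taubound}. Using homogeneity, we conclude that
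\[
 |\sigma_j-\sigma_1|(x,\nu)\le Ck^{-5/4}.
\]

Let $h_1=k^{-1/72}$. Then $h_1^{90}=k^{-5/4}$ and $h_1\le\gamma^{0.013}\ll h$. By the cone condition, each $x\in\Omega$ lies within distance $Ch_1$ of a ball of radius $h_1$ contained in $\Omega$. We apply \eqref{taylor} in the variables $(x,\xi)$, with $m=90$. For $x\in\Omega\cap\frac12B'\cap L_a$ and $\xi\in\Gamma$ with $1\le|\xi|\le2$, this gives
\[
 |\sigma_j-\sigma_1|_{12}(x,\xi)\le Ch_1^{78}=Ck^{-13/12}\le C\gamma^{1.02}.
\]
By \eqref{taubound}, Lemma~\ref{pointwise} applies with $\kappa=C\gamma^{1.02}$. Together with \eqref{volterra} it gives, at these points,
\begin{equation}\label{gronwall}
 |q|_2(x)\le C\gamma^{1.02}+C\int_{-\infty}^{w(x)}\sup_{L_t}|q|_2\dd t .
\end{equation}
This inequality also holds at the other points of $L_a$. Outside $\Omega$ its left side vanishes. On $L_a\setminus\frac12B'$ we have $\phi_{y_0}\le d_0$, so \eqref{flat} and \eqref{absurd} give $|q|_2\le C\eps^{1-2/s}\le C\gamma^2$.

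Gronwall's inequality, applied to $t\mapsto\sup_{L_t}|q|_2$, now turns \eqref{gronwall} into $\gamma\le C\gamma^{1.02}$. Since $0<\gamma\le Ca^s$, this is impossible for small $a$.
\end{proof}

The main result follows by iterating Proposition~\ref{layer}. Put $T_*=2\sqrt M\max_{x\in\overline\Omega}|x-o|$.

\begin{theorem}\label{main}
Under Assumption~\ref{apriori} there is $\delta_*>0$, depending only on the a priori data, such that the following holds for every finite $\delta_*$-dense set $S=\{y^0,\dots,y^{n-1}\}\subset U$ and every $k_0\ge10$.
\begin{itemize}
\item[(a)] Let $T>0$ and $\ell\ge8$. There are $C>0$ and $\theta\in(0,1)$ such that
\begin{equation}\label{holder}
 \|\rho'-\rho\|_{L^\infty}\le C\,E^\theta\,\|\rho'-\rho\|_{C^s}^{1-\theta}
\end{equation}
for all $\rho\in\cW\cap\cR(k_0)$ with $2\max_{x\in\overline\Omega}\phi_\rho(x,o)\le T$, and all $\rho'\in\cW$. Here
\[
 E=\max_{y\in S}\,\sup_{b\in U}\,\|(G_{\rho'}-G_\rho)(b,y,\cdot)\|_{H^{-\ell}(0,T)} .
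\]
The condition on $T$ is always satisfied by $T=T_*$.
\item[(b)] Let $p=\lceil s\rceil+10$, and let $u_\rho$ be the solution, vanishing for $t<0$, of the single equation
\[
 P_\rho u_\rho=\sum_{j=0}^{n-1}\dirac_{y^j}(x)\,\dirac^{(jp)}(t-jT_*).
\]
There are $C>0$ and $\theta\in(0,1)$ such that \eqref{holder} holds for all $\rho\in\cW\cap\cR(k_0)$ and $\rho'\in\cW$, with
\[
 E=\sup_{b\in U}\|(u_{\rho'}-u_\rho)(b,\cdot)\|_{H^{-8-np}(-1,\,nT_*)} .
\]
\end{itemize}
In particular, in both cases equality of the data implies $\rho'=\rho$.
\end{theorem}

\begin{proof}
We may assume that $\rho'\ne\rho$. In case (a), \eqref{data} holds with $D''=0$ and $\eps=E/\lambda$. In case (b), for $0<t<T_*$,
\[
 \partial_t^{-jp}(u_{\rho'}-u_\rho)(b,t+jT_*)=D_{\rho'}(b,y^j,t)+\sum_{i<j}\partial_t^{-(j-i)p}D_{\rho'}\big(b,y^i,t+(j-i)T_*\big).
\]
By Lemma~\ref{direct} the sum is $O(\lambda)$ in $H^{p-8}\subset H^{s+1}$. So \eqref{data} holds with $T=T_*$, $\ell=8+np$ and $\eps=CE/\lambda$.

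In both cases we may assume $\eps\le1$. The function $q_0$ vanishes on $\{r\le2R\}=\overline U$. Suppose that $|q_0|\le\eps'$ on $\{r\le r_0\}$, where $\eps'\ge\eps$. Let $x\in\Omega$ satisfy $r_0<r(x)\le r_0+a_1$, and let $x_0$ be the point with $r(x_0)=r_0$ on a minimizing geodesic from $o$ to $x$. For a fixed small $a_1$ we have $x_0\in\Omega'$ and $|x-x_0|<a_0$. Also $2r_0\le T$. Proposition~\ref{layer} then gives $|q_0(x)|\le C(\eps')^{1/(s+\ell+1)}$.

After at most $\lceil T/a_1\rceil$ such steps we have covered $\Omega$. Thus $\|q_0\|_{L^\infty}\le C\eps^\theta$. Multiplying by $\lambda$ gives \eqref{holder}.
\end{proof}

\begin{remark}
By Proposition~\ref{generic}, the one set $S$ serves all wavespeeds of $\cW$ that lie in an open dense subset of $1+\mathcal X$. The constants $C$ and $\theta$ are locally uniform on that subset. Taking $\eps=0$ in \eqref{data} also shows that $\rho'=\rho$ as soon as the records differ by functions bounded in $H^{s+1}(0,T)$, uniformly in $b$. So uniqueness uses only the singularities of the data, and needs no low frequencies.
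\end{remark}

\begin{remark}\label{necessary}
Estimate \eqref{holder} fails at $\rho=1$, even if every point of $U$ is used as a source. Fix $x_*\in\Omega$ and a unit vector $e\perp x_*-o$. Let $q_k=\chi(x)\cos(k\,e\cdot(x-x_*))$, where $\chi$ is a cutoff to a small neighborhood of $x_*$ with $\chi(x_*)=1$. As $\lambda\to0$, the quotient $D_{1+\lambda q_k}/\lambda$ converges in $H^{-8}(0,T)$, uniformly in $b,y\in U$. The limit has the transform
\[
 \omega^2\int q_k(x)\,\frac{e^{\ii\omega(|x-y|+|x-b|)}}{16\pi^2|x-y|\,|x-b|}\dd x .
\]
The gradient of $|x-y|+|x-b|$ has a positive component along $x_*-o$, bounded away from zero. So the full phase has gradient at least $c(k+|\omega|)$, and the limit is $O(k^{-\infty})$. Estimate \eqref{holder} would then give $1\le O(k^{-\infty})\,k^{s}$, which is false.
\end{remark}

\section{Lipschitz stability with band-limited data}\label{sec3}

We return to the Helmholtz equation. Let $S$ be as in Theorem~\ref{main}. For $K\ge2$, we measure the data at real frequencies by
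\[
 \mathcal E_K=\max_{y\in S}\,\sup_{b\in U}\int_0^K\big|(\hat G_{\rho'}-\hat G_\rho)(b,y,\omega)\big|\dd\omega .
\]

\begin{theorem}\label{band}
For every $k_0\ge10$ there are $C>0$ and $\theta\in(0,1)$, independent of $K$, such that
\begin{equation}\label{increasing}
 \|\rho'-\rho\|_{L^\infty}\le C\big(\mathcal E_K^{\,\theta}+K^{-2\theta}\big)
\end{equation}
for all $\rho\in\cW\cap\cR(k_0)$ and $\rho'\in\cW$. If in addition $\|\rho'-\rho\|_{C^s}\le L\|\rho'-\rho\|_{L^\infty}$ for some $L\ge1$, then
\begin{equation}\label{lipschitz}
 \|\rho'-\rho\|_{L^\infty}\le CL^{1/\theta}\,\mathcal E_K\qquad\text{whenever }K\ge CL^{1/(2\theta)} .
\end{equation}
\end{theorem}

\begin{proof}
Let $Q=\rho'-\rho$, and let $E$ be as in Theorem~\ref{main}(a), with $\ell=8$ and $T=T_*$. We show that
\begin{equation}\label{transfer}
 E\le C\big(\mathcal E_K+K^{-2}\|Q\|_{L^\infty}\big).
\end{equation}
Write $D=D_{\rho'}(b,y,\cdot)$. The function $\hat D$ is holomorphic in the upper half plane. It is continuous up to the real axis, because the Lippmann--Schwinger equation is uniquely solvable at each real frequency \cite[Chapter~8]{CK}. Also $\hat D(-\omega)=\overline{\hat D(\omega)}$. By Lemma~\ref{direct},
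\[
 |\hat D(z)|\le C|z|^4(\im z)^{-2}\|Q\|_{L^\infty},\qquad|z|\ge1,\quad0<\im z\le1 .
\]

Let $\psi\in C_c^\infty(0,T)$ with $\|\psi\|_{H^8}\le1$. Then $|\hat\psi(-z)|\le C\langle z\rangle^{-8}$ for $0\le\im z\le1$, and
\[
 \langle D,\psi\rangle=\frac1{2\pi}\int_{\im z=1}\hat D(z)\,\hat\psi(-z)\dd z .
\]
Discard the part $|\operatorname{Re}z|>K$, and insert the factor $(1-z^2/K^2)^2$ in the rest. Both operations cost $O(K^{-2}\|Q\|_{L^\infty})$. Now move the segment down to $[-K,K]$. On the two vertical sides the inserted factor is $O((\im z/K)^2)$, so they contribute $O(K^{-6}\|Q\|_{L^\infty})$. The real segment contributes $O(\mathcal E_K)$. This proves \eqref{transfer}.

Estimate \eqref{increasing} follows from \eqref{holder} and \eqref{transfer}. Under the additional hypothesis, \eqref{holder} gives $\|Q\|_{L^\infty}\le CL^{1/\theta}E$. For $K\ge CL^{1/(2\theta)}$ we can absorb the last term of \eqref{transfer}, and \eqref{lipschitz} follows.
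\end{proof}

\begin{remark}
Let $W_N\subset\mathcal X$ be a space of splines of fixed degree on a uniform cubical mesh, with $N$ cells meeting $\Omega$. The inverse inequality gives $L\le CN^{s/3}$ on $W_N$. Hence, for $\rho\in\cW\cap\cR(k_0)$ and every $\rho'\in\cW\cap(\rho+W_N)$,
\[
 \|\rho'-\rho\|_{L^\infty}\le CN^{s/(3\theta)}\,\mathcal E_K\qquad\text{for }K\ge CN^{s/(6\theta)} .
\]
Thus the stability constant and the bandwidth are polynomial in $N$, and the sources do not depend on $N$. This should be compared with the exponential bounds of \cite{BdHQ,BdHFS}, which concern piecewise constant wavespeeds at a fixed frequency.
\end{remark}

\begin{remark}
Let $\Lambda_\rho(z)$ be the Dirichlet-to-Neumann map of $-\Delta-z^2\rho$ on $\Omega$. On the line $\im z=1$, Lemma~\ref{direct} and interior regularity give $\|\hat G_\rho(\cdot,y,z)\|_{H^1(\Omega)}\le C|z|^2$. Alessandrini's identity \cite{Al} then gives $|\hat D(z)|\le C|z|^4\|\Lambda_{\rho'}(z)-\Lambda_\rho(z)\|$. So Theorem~\ref{band} remains true if $\mathcal E_K$ is replaced by
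\[
 \sup_{|\omega|\le K}\|\Lambda_{\rho'}(\omega+\ii)-\Lambda_\rho(\omega+\ii)\|_{\mathcal L(H^{1/2}(\partial\Omega),H^{-1/2}(\partial\Omega))}.
\]
\end{remark}

\end{document}
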